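\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Random matrices with a variance profile]{On random matrices with a variance profile: Determinant and Circular Law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two results on $n\times n$ random matrices whose entries are independent, have unequal variances, and are rescaled copies of one variable with, for instance, a bounded density. The first says that when the variances are small, the typical size of the determinant is given by its second moment on the exponential scale. The second is the circular law for every doubly stochastic variance profile whose largest entry tends to zero. No rate of decay and no connectivity of the profile is required.
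\end{abstract}

\maketitle

\section{Introduction}

Let $\xi$ be a real or complex random variable with $\E\xi=0$ and $\E|\xi|^2=1$, and let $S=(s_{ij})$ be an $n\times n$ matrix with non-negative entries. We study the random matrix
$$X=(\sqrt{s_{ij}}\,\xi_{ij})_{1\le i,j\le n},$$
where the $\xi_{ij}$ are independent copies of $\xi$. The matrix $S$ is the \emph{variance profile} of $X$. Throughout, $k$ denotes a number such that
$$s_{ij}\le 1/k\quad\text{for all } i,j.$$
Write $\log_-x=\max(0,-\log x)$. We call $\xi$ \emph{diffuse} if
\begin{equation}\label{diffuse}
\sup_{w\in\C}\E(\log_-|\xi-w|)^2<\infty .
\end{equation}
This holds whenever $\xi$ has a bounded density on $\R$ or on $\C$, and in particular for Gaussians. The law of $\xi$ is fixed, and constants may depend on it.

The main examples have $S$ doubly stochastic. For instance, $kS$ can be the adjacency matrix of any $k$-regular directed graph, which includes periodic band matrices in every dimension. We are concerned with two questions.

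\medskip
\noindent{\bf Question 1.} How far is $|\det X|^2$ typically from its mean?

\medskip
\noindent{\bf Question 2.} If $S$ is doubly stochastic and $k\to\infty$, do the eigenvalues of $X$ become uniformly distributed in the unit disk?
\medskip

We begin with Question 1. As observed by Godsil and Gutman \cite{GG}, the mean is the permanent $\per S$. For matrices of independent signs, Tao and Vu \cite{TV} showed that the typical value and the mean agree up to a factor $\exp(O(\sqrt{n\log n}))$. For Gaussian entries and arbitrary $S$, Barvinok \cite{Bar} showed that they agree up to $e^{O(n)}$, and the case $S=I$ shows that this cannot be improved in general. A factor $e^{o(n)}$ was obtained for profiles with comparable entries by Friedland, Rider and Zeitouni \cite{FRZ} and by Costello and Vu \cite{CV}, and under a strong connectivity assumption by Rudelson and Zeitouni \cite{RZ}.

Our first result needs no connectivity, and allows a deterministic shift.

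\begin{theorem}\label{det}
Let $\xi$ be diffuse. There is a function $\eps(k)$, depending only on $\xi$ and tending to zero as $k\to\infty$, such that the following holds for all sufficiently large $k$. Let $M$ be any complex $n\times n$ matrix, and put
$$F=\E|\det(X+M)|^2,\qquad H=\sum_{i,j}s_{ij}+\|M\|_{\HS}^2 .$$
If $F>0$, then
$$\E\,\bigl|\log|\det(X+M)|^2-\log F\bigr|\le 2+\eps(k)\,(H-\log F).$$
\end{theorem}

Thus $|\det(X+M)|^2=Fe^{o(n)}$ with probability $1-o(1)$ whenever $n,k\to\infty$, $H=O(n)$ and $F\ge e^{-O(n)}$. The last two conditions hold when $M=0$ and $S$ is doubly stochastic.

We now turn to Question 2. For an $n\times n$ matrix $A$, let $\mu_A$ be the probability measure giving mass $1/n$ to each eigenvalue, counted with multiplicity. When all the $s_{ij}$ equal $1/n$, the answer is the circular law, which goes back to Girko \cite{Gir} and Bai \cite{Bai} and was proved in its final form by Tao and Vu \cite{TV2}. Profiles with entries of size $O(1/n)$ were treated by Alt, Erd\H os and Kr\"uger \cite{AEK} and by Cook, Hachem, Najim and Renfrew \cite{CHNR}.

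Sparse deterministic profiles have been much harder, because the usual proof needs a lower bound on the least singular value of $X-zI$; see the survey \cite{TikICM}. Jain, Jana, Luh and O'Rourke \cite{JJLO} handled block band matrices with $k\ge n^{32/33+c}$, and Tikhomirov \cite{Tik} handled periodic band matrices with $k\ge n^{33/34+c}$. The best result we know for an arbitrary doubly stochastic profile is due to Han \cite{Han1}. It requires $k\ge n^{5/6+c}$ for Gaussian entries and $k\ge n^{8/9+c}$ for subgaussian ones. For profiles with a particular band or block structure, Han later reached $k\ge n^{1/2+c}$ \cite{Han2} and slowly growing $k$ \cite{Han3}.

Our second result answers Question 2 for all diffuse $\xi$.

\begin{theorem}\label{circ}
Let $\xi$ be diffuse, and let $S=S_n$ be doubly stochastic matrices with $\max_{i,j}s_{ij}\to0$ as $n\to\infty$. Then $\mu_X$ converges weakly, in probability, to the uniform distribution on the unit disk.
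\end{theorem}

The conclusion can fail when $k$ is bounded. A condition like \eqref{diffuse} is also needed, since the statement is false for every $\xi$ that has an atom (Proposition \ref{atom}). In particular our theorem does not contain the earlier results for discrete entries and $k$ a large power of $n$.

Theorem \ref{circ} is a case of a result for general profiles and shifts. Put
\begin{equation}\label{udef}
u(z)=\frac1{2n}\log\E|\det(X+M-zI)|^2,\qquad \nu_{S,M}=\frac1{2\pi}\Delta u .
\end{equation}
We will see that $\nu_{S,M}$ is a probability measure that does not depend on the law of $\xi$.

\begin{theorem}\label{general}
Let $\xi$ be diffuse. Suppose that $S=S_n$ and $M=M_n$ satisfy $\max_{i,j}s_{ij}\to0$ and $\sum_{i,j}s_{ij}+\|M\|_{\HS}^2=O(n)$. Then for every smooth compactly supported $f$,
$$\E\Bigl|\int f\,d\mu_{X+M}-\int f\,d\nu_{S,M}\Bigr|\to0 .$$
\end{theorem}

The proof joins two ideas that are used separately in \cite{TV}. The first is to expose the rows one at a time and write the squared determinant as a product of quadratic forms. Each form concentrates near its mean if it is spread over many directions. In \cite{TV} the forms are squared distances to subspaces, and only the last few fail to be spread. For a general profile we use conditional second moments, as Barvinok \cite{Bar} did, and it is no longer clear that most of the forms are spread.

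The second idea, which \cite{TV} develops from the work of Kahn, Koml\'os and Szemer\'edi \cite{KKS}, is to replace some rows by differently distributed vectors, each of which gains a definite factor, and to compare the total gain with a trivial upper bound. (See \cite{HKSS} for a recent use.) Whenever a form has a dominant direction, we replace the row by one with extra variance in that direction. This multiplies the second moment by almost $k$ and adds at most $1$ to the expected squared length of the row. By Hadamard's inequality, it can happen for only $o(n)$ rows. No estimate on singular values is needed.

The paper is organized as follows. Section \ref{forms} contains the estimates for a single row, and Section \ref{swap} proves Theorem \ref{det}. In Section \ref{perm} we estimate the permanent of $S+tI$, and in Section \ref{eigen} we prove Theorems \ref{circ} and \ref{general}. Section \ref{ext} gives a polynomial error term for Barvinok's estimator, an application to long products, and the counterexamples.

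\section{Linear and quadratic forms in a random vector}\label{forms}

In this section $\xi$ is diffuse, and $x=(\xi_1,\dots,\xi_m)$ is a vector of independent copies of $\xi$. No constant depends on $m$. We write $c\cdot x=\sum_jc_j\xi_j$.

For a real random variable $V$, let $\mathcal Q(V,r)=\sup_y\P(y\le V\le y+r)$. We recall the Kolmogorov--Rogozin inequality.

\begin{lemma}[\cite{Rog}]\label{KR}
If $V_1,\dots,V_m$ are independent real random variables and $0<\lambda_j\le r$ for all $j$, then
$$\mathcal Q\Bigl(\sum_jV_j,r\Bigr)\le Cr\Bigl(\sum_j\lambda_j^2\bigl(1-\mathcal Q(V_j,\lambda_j)\bigr)\Bigr)^{-1/2},$$
where $C$ is an absolute constant.
\end{lemma}

We use it to pass from \eqref{diffuse} to arbitrary linear forms.

\begin{lemma}\label{linear}
There is a constant $C_0$ such that for all $c\in\C^m$ and $c_0\in\C$ with $|c|^2+|c_0|^2=1$,
$$\E\bigl(\log_-|c\cdot x+c_0|^2\bigr)^2\le C_0^2 .$$
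\end{lemma}

\begin{proof}
Put $V=c\cdot x+c_0$. We first show that
\begin{equation}\label{unit}
\E(\log_-|V|)^2=O(1)\quad\text{when $|c|=1$ and $c_0$ is arbitrary.}
\end{equation}
We may assume that all the $c_j$, $j\ge1$, are non-zero. With $\tau=\max_{j\ge1}|c_j|$, we have
$$\log_-|V|\le\log_-(|V|/\tau)+\log_-\max(|V|,\tau).$$
The first term is bounded in $L^2$. To see this, condition on all the variables except one whose coefficient has modulus $\tau$, and apply \eqref{diffuse}.

For the second term, use \eqref{diffuse} to choose $0<\lambda\le1$ such that $\P(|\xi-w|\le\lambda)\le1/2$ for all $w$. For each $j$, either the real or the imaginary part of $c_j\xi_j$ satisfies $\mathcal Q(\cdot,\lambda|c_j|)\le3/4$. Otherwise $c_j\xi_j$ would lie in a square of side $\lambda|c_j|$ with probability greater than $1/2$. One of the two choices therefore works for a set of indices on which $\sum|c_j|^2\ge1/2$. Lemma \ref{KR}, applied to that part of $V$, gives $\P(|V|\le r)=O(r)$ for $r\ge\tau$. Hence
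$$\E\bigl(\log_-\max(|V|,\tau)\bigr)^2=\int_\tau^1 2\log(1/r)\,\P(|V|<r)\,\frac{dr}r=O(1),$$
which proves \eqref{unit}.

Now let $|c|^2+|c_0|^2=1$ and $\rho=|c|$. The case $\rho=0$ is trivial. Otherwise
$$\log_-|V|\le\log2+\mathbf 1_{\{|V|<1/2\}}\log(1/\rho)+\log_-|V/\rho| .$$
We have $\P(|V|<1/2)\le9\rho^2$. This is obvious if $\rho>1/3$, and follows from Chebyshev's inequality if $\rho\le1/3$, since then $|c_0|>5/6$. So the middle term is bounded in $L^2$, and the last one is bounded by \eqref{unit}.
\end{proof}

The next lemma takes the place of the estimate in \cite{TV} for the distance from a random vector to a subspace, where $B$ is a multiple of an orthogonal projection. We write $\|B\|$ for the operator norm.

\begin{lemma}\label{quad}
Let $Q=|Bx+b|^2$, where $B$ is a matrix and $b$ is a vector, and suppose that $\E Q=\|B\|_{\HS}^2+|b|^2$ is positive.
\begin{enumerate}
\item[(i)] We have $\E(\log_-(Q/\E Q))^2\le C_0^2$. In particular $Q>0$ almost surely, and $\E\log Q\ge\log\E Q-C_0$.
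\item[(ii)] If $\E Q=1$ and $\|B\|^2\le a$, then $\E\log Q\ge-\delta(a)$. Here $\delta(a)\ge0$ depends only on $a$ and $\xi$, and $\delta(a)\to0$ as $a\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Expanding in coordinates, we can write $Q/\E Q$ as a convex combination of variables $|V|^2$, where each $V$ is a normalized form as in Lemma \ref{linear}. Since $(\log_-y)^2$ is a convex function of $y$, part (i) follows.

For (ii), let $A=B^*B$. Then $\operatorname{tr}A\le1$ and $\|A\|_{\HS}^2\le\|A\|\operatorname{tr}A\le a$. We have
$$Q-1=\sum_jA_{jj}(|\xi_j|^2-1)+\sum_{j\ne l}A_{jl}\overline{\xi_j}\xi_l+2\operatorname{Re}(b^*Bx).$$
The second term has $L^2$ norm at most $\sqrt{2a}$, and the third has $L^2$ norm at most $2\sqrt a$. In the first term we truncate $|\xi_j|^2$ at $a^{-1/4}$, estimating the centered truncated sum in $L^2$ and the remainder in $L^1$. This gives
$$\E|Q-1|\le\gamma:=4\sqrt a+a^{1/4}+2\,\E\bigl(|\xi|^2\mathbf 1_{\{|\xi|^2>a^{-1/4}\}}\bigr),$$
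and $\gamma\to0$ as $a\to0$. If $Q\ge1/2$, then $\log_-Q\le2|Q-1|$. Also $\P(Q<1/2)\le2\gamma$. By (i) and Cauchy--Schwarz,
$$\E\log_-Q\le2\gamma+C_0\sqrt{2\gamma}=:\delta(a).\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{det}}\label{swap}

Let $Y=X+M$. Its rows are
$$Y_i=m_i+x_iD_i,$$
where $m_i$ is the $i$th row of $M$, $x_i=(\xi_{i1},\dots,\xi_{in})$, and $D_i$ is the diagonal matrix with entries $\sqrt{s_{i1}},\dots,\sqrt{s_{in}}$. Let $Y_1',\dots,Y_n'$ be the rows of an independent copy of $Y$. For $0\le i\le n$ and $y_1,\dots,y_i\in\C^n$, define
\begin{align*}
F_i(y_1,\dots,y_i)&=\E|\det(y_1,\dots,y_i,Y'_{i+1},\dots,Y'_n)|^2,\\
L_i(y_1,\dots,y_i)&=\E\log|\det(y_1,\dots,y_i,Y'_{i+1},\dots,Y'_n)|^2 .
\end{align*}
The first quantity is finite, so the second is well defined in $[-\infty,\infty)$. Where $F_i>0$, put
$$G_i=\log F_i-L_i .$$
Then $F_0=F$ and $G_n=0$. Our task is to bound $G_0$.

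The function $F_i$ is a non-negative Hermitian form in its last argument. So if $y_1,\dots,y_{i-1}$ are fixed and $F_{i-1}>0$, we can write
\begin{equation}\label{ratio}
\frac{F_i(y_1,\dots,y_{i-1},m_i+xD_i)}{F_{i-1}(y_1,\dots,y_{i-1})}=|Bx+b|^2,\qquad \|B\|_{\HS}^2+|b|^2=1,
\end{equation}
where $x$ is read as a column on the right. Jensen's inequality, and Lemma \ref{quad}(i) with downward induction on $i$, give
\begin{equation}\label{crude}
0\le G_i\le C_0(n-i).
\end{equation}
This is Barvinok's bound. In particular $L_i$ is finite wherever $F_i>0$.

\begin{remark}
If $S$ is constant and $M=0$, then \eqref{ratio} is the squared distance from $x$ to the span of $y_1,\dots,y_{i-1}$, divided by $n-i+1$. In that case $\|B\|^2=1/(n-i+1)$.
\end{remark}

Fix $0<a<1$, and let $\omega_1,\dots,\omega_n$ be further independent copies of $\xi$. We build a new random matrix $\widetilde Y$ one row at a time. Suppose that $\widetilde Y_1,\dots,\widetilde Y_{i-1}$ have been chosen with $F_{i-1}>0$, and let $B$ and $b$ be given by \eqref{ratio} for these rows.
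\begin{itemize}
\item If $\|B\|^2\le a$, we \emph{keep} row $i$ and set $\widetilde Y_i=Y_i$.
\item If $\|B\|^2>a$, we \emph{replace} row $i$. We choose a unit vector $v_i$ with $|Bv_i|^2>a$ and set
$$\widetilde Y_i=Y_i+\sqrt k\,\omega_iv_iD_i .$$
\end{itemize}
Note that $|Bv|^2=F_i(\widetilde Y_1,\dots,\widetilde Y_{i-1},vD_i)/F_{i-1}$. Taking $v_i$ to be the first suitable vector in a fixed countable dense subset of the sphere, we see that the decision and $v_i$ are measurable functions of the earlier rows. In both cases $F_i>0$ almost surely by Lemma \ref{quad}(i), so the construction can continue.

Let $N$ be the number of replaced rows. The next lemma says that a replacement has only a modest effect on the gap $G_i$, but a large effect on $F_i$.

\begin{lemma}\label{main}
We have
\begin{equation}\label{gap}
G_0\le\delta(a)n+\bigl(\log(1/a)+2C_0\bigr)\E N
\end{equation}
and
\begin{equation}\label{gain}
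\E\log|\det\widetilde Y|^2\ge\log F-\delta(a)n+\bigl(\log(1+ak)-C_0\bigr)\E N .
\end{equation}
\end{lemma}

\begin{proof}
We evaluate $F_i$, $L_i$ and $G_i$ at $\widetilde Y_1,\dots,\widetilde Y_i$. Write $\E_i$ for expectation over $x_i$ and $\omega_i$, with the earlier variables fixed.

If row $i$ is kept, then Lemma \ref{quad}(ii) and the definition of $L_{i-1}$ give
\begin{equation}\label{kept}
\E_i\log F_i\ge\log F_{i-1}-\delta(a),\qquad \E_iL_i=L_{i-1}.
\end{equation}

Suppose that row $i$ is replaced. Then
$$F_i/F_{i-1}=|Bx_i+\sqrt k\,\omega_iBv_i+b|^2$$
is a form in $n+1$ independent copies of $\xi$. Its mean is $1+k|Bv_i|^2$, which lies between $1+ak$ and $1+k$. By Lemma \ref{quad}(i),
\begin{equation}\label{repF}
\E_i\log F_i\ge\log F_{i-1}+\log(1+ak)-C_0 .
\end{equation}

To bound $L_i$ from above, fix $Y'_{i+1},\dots,Y'_n$ as well. The determinant is linear in its $i$th row, so
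$$\det(\widetilde Y_1,\dots,\widetilde Y_{i-1},m_i+xD_i,Y'_{i+1},\dots,Y'_n)=c\cdot x+c_0$$
for some $c$ and $c_0$. By Jensen's inequality and then Lemma \ref{linear},
\begin{align*}
\E_i\log|c\cdot(x_i+\sqrt k\,\omega_iv_i)+c_0|^2
&\le\log\bigl(|c|^2+k|c\cdot v_i|^2+|c_0|^2\bigr)\\
&\le\log(1+k)+\log\bigl(|c|^2+|c_0|^2\bigr)\\
&\le\log(1+k)+C_0+\E_i\log|c\cdot x_i+c_0|^2 .
\end{align*}
Now average over $Y'_{i+1},\dots,Y'_n$. Fubini's theorem applies because the positive parts are integrable, and we obtain
\begin{equation}\label{repL}
\E_iL_i\le L_{i-1}+\log(1+k)+C_0 .
\end{equation}

Since $(1+ak)/(1+k)\ge a$, subtracting \eqref{repL} from \eqref{repF} gives
$$\E_iG_i\ge G_{i-1}-\log(1/a)-2C_0$$
for a replaced row. For a kept row, \eqref{kept} gives $\E_iG_i\ge G_{i-1}-\delta(a)$. The $G_i$ are bounded by \eqref{crude}, so we may take expectations and sum over $i$. As $G_n=0$, this proves \eqref{gap}.

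Each $\log(F_i/F_{i-1})$ is integrable, by Lemma \ref{quad}(i) and because the conditional mean of the ratio lies in $[1,1+k]$. Summing \eqref{kept} and \eqref{repF} in the same way, and using $F_n=|\det\widetilde Y|^2$, we obtain \eqref{gain}.
\end{proof}

We can now finish the proof. Since $s_{ij}\le1/k$, we have $k|v_iD_i|^2\le1$. The variable $\omega_i$ has mean zero and is independent of $Y_i$ and of the earlier rows, so
$$\E|\widetilde Y_i|^2\le\E|Y_i|^2+1 .$$
Hadamard's inequality and $\log y\le y-1$ now give
$$\E\log|\det\widetilde Y|^2\le\sum_i\bigl(\E|\widetilde Y_i|^2-1\bigr)\le H .$$
Put $\Lambda=H-\log F$. The same two inequalities give $F\le\prod_i\E|Y_i|^2\le e^{H-n}$, so $\Lambda\ge n$.

Take $a=(\log k)^{-4}$. For large $k$, \eqref{gain} yields
$$\E N\le\frac{\Lambda+\delta(a)n}{\log(1+ak)-C_0}=O\Bigl(\frac{\Lambda}{\log k}\Bigr).$$
Inserting this in \eqref{gap}, we find that $G_0\le\eps(k)\Lambda$, where
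$$\eps(k)=\delta\bigl((\log k)^{-4}\bigr)+O\Bigl(\frac{\log\log k}{\log k}\Bigr).$$
Finally, let $Z=|\det Y|^2/F$. Then $\E Z=1$, $\E\log Z=-G_0$, and $|\log Z|\le2Z-\log Z$. Hence $\E|\log Z|\le2+G_0$, which proves Theorem \ref{det}. \qed

\section{The permanent of a shifted doubly stochastic matrix}\label{perm}

Write $A[U,V]$ for the submatrix of $A$ with rows in $U$ and columns in $V$. Empty determinants and permanents equal $1$. Distinct multilinear monomials in the $\xi_{ij}$ are orthonormal, so expanding the determinant gives
\begin{equation}\label{second}
\E|\det(X+M)|^2=\sum_{|U|=|V|}\per S[U,V]\;\bigl|\det M[U^c,V^c]\bigr|^2 .
\end{equation}
In particular,
\begin{equation}\label{charpoly}
\E|\det(X-zI)|^2=\sum_U|z|^{2(n-|U|)}\per S[U,U]=\per(S+|z|^2I).
\end{equation}
In this section we evaluate the right-hand side. Define $g(t)=t-1$ for $0\le t\le1$, and $g(t)=\log t$ for $t\ge1$.

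\begin{proposition}\label{perprop}
If $S$ is doubly stochastic and $k$ is sufficiently large, then uniformly in $t\ge0$,
$$g(t)-\frac3k\le\frac1n\log\per(S+tI)\le g(t)+O(k^{-1/6}).$$
\end{proposition}

We use two classical inequalities. Schrijver's inequality \cite{Sch} says that for every doubly stochastic matrix $(p_{ij})$,
\begin{equation}\label{schrijver}
\per\bigl(p_{ij}(1-p_{ij})\bigr)\ge\prod_{i,j}(1-p_{ij}).
\end{equation}
Br\`egman's inequality \cite{Bre} says that a square $0/1$ matrix with row sums $d_i\ge1$ has permanent at most $\prod_i(d_i!)^{1/d_i}$. The latter has the following well-known consequence (compare \cite{Sou}).

\begin{lemma}\label{bregman}
Let $k\ge1$, and let $A$ be an $m\times m$ matrix with entries in $[0,1/k]$ and row sums $r_i\le1$. Then
$$\per A\le e^{-m}\prod_{i=1}^m(r_i+\kappa),\qquad\text{where }\kappa=\frac{3+\log(k+1)}k .$$
\end{lemma}

\begin{proof}
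We may assume that all $r_i>0$. The $i$th row of $kA$ is a convex combination of $0/1$ vectors with at most $d_i=\lceil kr_i\rceil$ ones. The permanent is linear in each row and $(d!)^{1/d}$ increases with $d$, so $\per(kA)\le\prod_i(d_i!)^{1/d_i}$. From $d!\le e\sqrt d\,(d/e)^d$ and the bound $e^y\le1+2y$ on $[0,1]$, we get $(d!)^{1/d}\le(d+2+\log d)/e$. The claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{perprop}]
We start with the lower bound. For $t\ge1$ it follows from $\per(S+tI)\ge t^n$. For $t<1$, let $(p_{ij})=(1-t)S+tI$. Then $1-p_{ii}=(1-t)(1-s_{ii})$, and the matrix $(p_{ij}(1-p_{ij}))$ is entrywise at most $(1-t)(S+tI)$. Applying \eqref{schrijver} and cancelling $(1-t)^n$, we obtain
$$\per(S+tI)\ge\prod_i(1-s_{ii})\prod_{i\ne j}\bigl(1-(1-t)s_{ij}\bigr)\ge e^{-(1-t)n-3n/k}.$$
Here we used $\log(1-y)\ge-y-y^2$ on $[0,1/2]$, and $\sum_{i,j}s_{ij}^2\le n/k$.

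For the upper bound, let $U\subseteq\{1,\dots,n\}$ and put $r_i(U)=\sum_{j\in U}s_{ij}$ for all $1\le i\le n$. The columns of $S$ sum to $1$, so $\sum_{i=1}^nr_i(U)=|U|$. Lemma \ref{bregman} therefore gives
\begin{equation}\label{minor}
\per S[U,U]\le\prod_{i\in U}(r_i(U)+\kappa)\prod_{i=1}^ne^{-r_i(U)} .
\end{equation}

As in mean-field bounds for partition functions (see for example \cite{BM}), we approximate the vectors $r(U)$ by members of a small family. Let $\theta=k^{-1/3}$ and $\beta=k^{-1/6}$, so that $\kappa\le\beta$ for large $k$. Form a random subset $T$ of $U$ by keeping each element independently with probability $\theta$, and put $\rho_i(T)=r_i(T)/\theta$. Then $\rho_i(T)$ has mean $r_i(U)$ and variance at most $1/(k\theta)=\theta^2$. Hence for each $U$ there is a set $T$ with
$$|T|+\sum_{i=1}^n|\rho_i(T)-r_i(U)|\le2\theta n .$$
Since $r_i+\kappa\le(\rho_i+\beta)\exp(|\rho_i-r_i|/\beta)$, for this $T$ we deduce from \eqref{minor} that
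$$\per S[U,U]\le e^{4\beta n}\prod_{i\in U}(\rho_i(T)+\beta)\prod_{i=1}^ne^{-\rho_i(T)} .$$
Multiply by $t^{n-|U|}$, and sum the right-hand side over all pairs $(U,T)$ with $|T|\le2\theta n$. This gives
$$\per(S+tI)\le e^{4\beta n}\sum_{|T|\le2\theta n}\ \prod_{i=1}^n\bigl(t+\beta+\rho_i(T)\bigr)e^{-\rho_i(T)} .$$
Now $\max_{\rho\ge0}(y+\rho)e^{-\rho}=e^{g(y)}$, and $g(t+\beta)\le g(t)+\beta$. The number of sets $T$ is at most $\exp(O(\theta\log(1/\theta)n))=e^{O(\beta n)}$. This proves the upper bound.
\end{proof}

\section{Proof of Theorems \ref{circ} and \ref{general}}\label{eigen}

By \eqref{second}, applied to $M-zI$, the function $e^{2nu(z)}$ from \eqref{udef} is a finite sum of squared moduli of polynomials in $z$, and does not depend on the law of $\xi$. So $u$ is subharmonic. One of these polynomials is $\det(M-zI)$ and the others have degree less than $n$. Hence $u(z)=\log|z|+o(1)$ as $z\to\infty$, so that $\nu_{S,M}$ is a probability measure. We also have
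\begin{equation}\label{ulower}
u(z)\ge\frac1n\log|\det(M-zI)| .
\end{equation}

\begin{proof}[Proof of Theorem \ref{general}]
Choose $k=k_n\to\infty$ with $s_{ij}\le1/k$. Let $K$ be the support of $f$, and put
$$w(z)=\frac1n\log|\det(X+M-zI)| .$$
Since $\mu_{X+M}=\frac1{2\pi}\Delta w$ in the sense of distributions,
$$\int f\,d\mu_{X+M}-\int f\,d\nu_{S,M}=\frac1{2\pi}\int_K\Delta f(z)\,(w(z)-u(z))\,d^2z .$$
Apply Theorem \ref{det} with $M-zI$ in place of $M$. By \eqref{ulower}, this is allowed whenever $z$ is not an eigenvalue of $M$. For $z\in K$ we have $H=O(n)$, so
$$\E|w(z)-u(z)|\le\frac1n+\eps(k)\bigl(O(1)-u(z)\bigr).$$
If $\lambda_1,\dots,\lambda_n$ are the eigenvalues of $M$, then \eqref{ulower} gives
$$\int_K-u(z)\,d^2z\le\frac1n\sum_j\int_{\C}\log_-|z-\lambda_j|\,d^2z=\frac\pi2 .$$
Therefore $\int_K\E|w-u|\,d^2z=O(1/n+\eps(k))$, which tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{circ}]
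Take $M=0$. By \eqref{charpoly} and Proposition \ref{perprop}, $u(z)$ converges uniformly to $\frac12g(|z|^2)$. This function equals $(|z|^2-1)/2$ in the unit disk and $\log|z|$ outside it. Its Laplacian, divided by $2\pi$, is the uniform distribution $\mu_\circ$ on the disk.

Theorem \ref{general} now shows that $\int f\,d\mu_X\to\int f\,d\mu_\circ$ in probability for every smooth compactly supported $f$. Since $\mu_\circ$ is a probability measure, this implies weak convergence in probability.
\end{proof}

\begin{remark}
For $M=0$ and any profile, \eqref{charpoly} shows that $\nu_{S,0}$ is invariant under rotations. With $p(t)=\per(S+tI)$, it gives mass $tp'(t)/(np(t))$ to the disk of radius $\sqrt t>0$ about the origin.
\end{remark}

\section{Extensions and Refinements}\label{ext}

\subsection{A polynomial error term for Barvinok's estimator}
Hadamard's inequality loses a factor $e^{O(n)}$, which is why Section \ref{swap} saves only a logarithm of $k$. For doubly stochastic profiles a better upper bound is available.

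\begin{theorem}\label{poly}
Let $\xi$ be a standard real Gaussian, and let $S$ be doubly stochastic with entries at most $1/k$, where $k\ge2$. With probability $1-O(n^{-1/3})$,
$$(\det X)^2=\per S\cdot\exp\bigl(O(nk^{-1/3}\log k)\bigr).$$
\end{theorem}

For dense, well connected profiles the bound in \cite{RZ} is sharper. The point here is that $S$ is arbitrary.

\begin{proof}
We first show that $G_0=O(nk^{-1/3}\log k)$. By \eqref{crude} we may assume that $k$ is large. Note that $k\le n$. Run the construction of Section \ref{swap} with $M=0$ and $a=1/q$, where $q=\lceil k^{1/3}\rceil$.

At a kept row we have $b=0$. The form \eqref{ratio} is then distributed as $\sum_j\lambda_j\xi_j^2$, where $0\le\lambda_j\le1/q$ and $\sum_j\lambda_j=1$. The vector $(\lambda_j)$ is a convex combination of uniform distributions on sets of size $q$. By concavity and Jensen's inequality,
$$\E\log\sum_j\lambda_j\xi_j^2\ge\E\log(\chi_q^2/q)\ge-\log\E(q/\chi_q^2)=\log(1-2/q).$$
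So Lemma \ref{main} holds with $\delta(a)=O(a)$.

Write $\widetilde Y=X+R$, and let $0<\eta\le1$. The matrix $X+R$ is the product of the $n\times2n$ matrix $(X\ \ \eta I)$ and the $2n\times n$ matrix with blocks $I$ and $R/\eta$. The Cauchy--Binet formula and the inequalities of Cauchy--Schwarz and Hadamard give
$$|\det\widetilde Y|^2\le\det(XX^*+\eta^2I)\det(I+\eta^{-2}RR^*)\le\det(XX^*+\eta^2I)\prod_i\bigl(1+\eta^{-2}|R_i|^2\bigr).$$
The row $R_i$ is zero if row $i$ is kept, and $\E_i|R_i|^2\le1$ if it is replaced. Hence
\begin{equation}\label{better}
\E\log|\det\widetilde Y|^2\le\log\E\det(XX^*+\eta^2I)+\log(1+\eta^{-2})\,\E N .
\end{equation}

Let $p_m=\sum_{|U|=|V|=n-m}\per S[U,V]$, and let $J$ be the matrix of ones. Then
$$\E\det(XX^*+\eta^2I)=\sum_m\eta^{2m}p_m,\qquad \per(S+\eta J/n)=\sum_m m!\,(\eta/n)^mp_m .$$
The second identity gives $\eta^{2m}p_m\le\frac{(\eta n)^m}{m!}\per(S+\eta J/n)$. The matrix $(S+\eta J/n)/(1+\eta)$ is doubly stochastic with entries at most $1/k$, so by Lemma \ref{bregman},
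$$\E\det(XX^*+\eta^2I)\le e^{\eta n}\per(S+\eta J/n)\le e^{(-1+2\eta+\kappa)n}.$$
On the other hand, $F=\per S\ge e^{-n-3n/k}$ by Proposition \ref{perprop}.

Choose $\eta^2=2e^{C_0+1}/(ak)$. Then $\eta=O(k^{-1/3})$ and
$$\log(1+ak)-C_0-\log(1+\eta^{-2})\ge1 .$$
Comparing \eqref{gain} with \eqref{better}, we get $\E N=O(nk^{-1/3})$. The bound on $G_0$ now follows from \eqref{gap}.

By Lemma \ref{linear}, the variance of $\log(\det X)^2$ given all rows but one is $O(1)$. The Efron--Stein inequality shows that its total variance is $O(n)$. Since $nk^{-1/3}\ge n^{2/3}$, Chebyshev's inequality completes the proof.
\end{proof}

\subsection{Products with arbitrarily many factors}
Let $n=mk$, and split the indices into $m$ classes of size $k$, arranged in a cycle. Set $s_{ij}=1/k$ if $j$ lies in the class following that of $i$, and $s_{ij}=0$ otherwise. This profile is doubly stochastic. The matrix $X$ then consists of $m$ independent $k\times k$ blocks $X^{(1)},\dots,X^{(m)}$, whose entries are independent copies of $\xi/\sqrt k$, and
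\begin{equation}\label{cyclic}
\det(zI-X)=\det\bigl(z^mI-X^{(1)}\cdots X^{(m)}\bigr).
\end{equation}
So the eigenvalues of $X$ are the $m$th roots of the eigenvalues of the product, and Theorem \ref{circ} gives the following.

\begin{corollary}
Let $\xi$ be diffuse, let $k\to\infty$, and let $m=m(k)\ge1$ be arbitrary. If $\lambda_1,\dots,\lambda_k$ are the eigenvalues of $X^{(1)}\cdots X^{(m)}$, then the empirical distribution of the numbers $|\lambda_j|^{2/m}$ converges weakly, in probability, to the uniform distribution on $[0,1]$.
\end{corollary}

\subsection{The hypotheses of Theorem \ref{circ}}
The condition $k\to\infty$ cannot be omitted. If $X$ is block diagonal with Gaussian blocks of a fixed size, then $\mu_X$ tends to the mean eigenvalue distribution of one block, which has unbounded support.

It is also not enough that most rows and columns of $S$ sum to $1$. Let $s_{ij}=1/k$ for $0<j-i\le k$ and $s_{ij}=0$ otherwise, where $k=o(n)$. Then all but $o(n)$ rows and columns sum to $1$, but $X$ is nilpotent.

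Finally, \eqref{diffuse} cannot be dropped.

\begin{proposition}\label{atom}
If $\xi$ has an atom, then there is a sequence of doubly stochastic profiles with $\max_{i,j}s_{ij}\to0$ for which $\mu_X$ converges in probability to the point mass at the origin.
\end{proposition}

\begin{proof}
Suppose that $\P(\xi=w)=p>0$. Use the cyclic profile above, with $k\to\infty$ and $m=\lceil kp^{-k^2}\rceil$. With probability at least $1-e^{-k}$, some block has all its entries equal to $w/\sqrt k$. The product of the blocks then has rank at most one. By \eqref{cyclic}, at most $m=n/k$ eigenvalues of $X$ are non-zero.
\end{proof}

In this example $k$ is of order $\sqrt{\log n}$. Our argument does not decide whether the circular law holds for $\pm1$ entries and all doubly stochastic profiles once $k$ is, say, a small power of $n$.

\end{document}
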